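# Arithmetic Riemann–Roch for the Cappell–Miller torsion in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define complex-valued arithmetic characteristic numbers for vector bundles with connections of type (1,1), in particular for non-unitary flat bundles. We prove an arithmetic Riemann–Roch theorem and a curvature theorem for their Cappell–Miller torsion, in every dimension and rank. Such Riemann–Roch formulas were known only for curves. The main step is a holonomy theorem for open paths: it computes the transport of the determinant of cohomology between two algebraic structures on one smooth bundle.

## 1. Introduction

### 1.1. The problem and previous results

A *paired bundle* $\mathbf E=(E,F,h)$ on a complex manifold consists of two holomorphic vector bundles and a smooth perfect sesquilinear pairing $h:E\times F\to\mathbb C$. It determines a connection $\nabla_h$ on $E$ by
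$$\nabla_h^{0,1}=\bar\partial_E,\qquad \partial h(e,e')=h(\nabla_h^{1,0}e,e')\quad\text{for holomorphic }e'.$$
The curvature has type (1,1). Every connection with curvature of type (1,1) arises in this way, with $F$ the antidual of $E$. Hermitian holomorphic bundles are examples, and so are all flat bundles.

Cappell and Miller [CM] attached a complex-valued analytic torsion to such a connection on a compact Hermitian manifold $X$. We view it as a sesquilinear pairing $h_{CM}$ between $\lambda(E)=\det H^\bullet(X,E)$ and $\lambda(F)$. For Hermitian bundles it is the Quillen metric. They conjectured that the theorems of Bismut, Gillet, Lebeau and Soulé on Quillen metrics have complex-valued analogues. The best previous results are these.

- Freixas i Montplet and Wentworth [FW] treated flat line bundles on curves. They defined intersection numbers in $\mathbb C/\pi i\mathbb Z$ on arithmetic surfaces and proved an arithmetic Riemann–Roch theorem.
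- Eriksson, Freixas i Montplet and Wentworth [EFW] extended Deligne's Riemann–Roch isometry to irreducible flat bundles on Riemann surfaces.
- In any dimension, Liu and Yu [LY] computed the dependence of $h_{CM}$ on the Kähler metric, and Su [Su] found its asymptotics under positive twists.
- Eriksson and Freixas i Montplet [EF] constructed an algebraic Deligne–Riemann–Roch isomorphism in all dimensions. That work does not treat analytic torsion.

The proofs in [FW] and [EFW] use analytic continuation from the unitary locus of a moduli space of flat bundles. In higher dimension a flat bundle need not deform to a unitary one. To my knowledge, no Riemann–Roch formula for $h_{CM}$ was known in dimension at least two.

### 1.2. Results

Let $A$ be $\mathbb Z$ or a subfield of $\mathbb C$, with fraction field $k$. Allowing all determinations of the argument, put
$$\Lambda_A=\log|A^\times|+i\arg A^\times,\qquad \mathbb T=\mathbb R\big/\tfrac1{2\pi}\arg k^\times .$$
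Thus $\Lambda_{\mathbb Z}=\pi i\mathbb Z$.

Let $\mathcal X$ be regular, flat and projective over $A$, of relative dimension $n$, with generic fibre $X$. Schemes over rings of integers are regarded as schemes over $\mathbb Z$. Fix a Kähler metric on $X(\mathbb C)$, invariant under conjugation if $A\subset\mathbb R$.

A paired bundle on $\mathcal X$ consists of two vector bundles on $\mathcal X$ and a pairing over $X(\mathbb C)$. For $A$-bases $e,e'$ of $\lambda(E),\lambda(F)$, set
$$\deg^\sharp\lambda(\mathbf E)=-\log h_{CM}(e,e')\in\mathbb C/\Lambda_A .$$

In §5 we define numbers $\deg^\sharp(\Phi(\mathbf E)\cdot y)\in\mathbb C/\Lambda_A$. Here $\Phi$ is an integral polynomial in the Chern classes of one or several paired bundles, and $y\in\widehat{CH}(\mathcal X)$. The definition uses only cycles, Green currents and Chern–Simons forms. For Hermitian bundles these numbers are twice those of Gillet and Soulé.

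Let $N$ be an even integer for which the universal polynomial $\Psi=N[\mathrm{ch}\cdot\mathrm{Td}]_{n+1}$ has integer coefficients. For $n=1$ one can take $N=12$. Let $R$ be the Gillet–Soulé genus.

**Theorem A (arithmetic Riemann–Roch).** *For every paired bundle on $\mathcal X$,*
$$\deg^\sharp\lambda(\mathbf E)=\deg^\sharp\big(\mathrm{ch}(\mathbf E)\cdot\widehat{\mathrm{Td}}(\mathcal X)\big)-\int_{X(\mathbb C)}\mathrm{ch}(E)\,\mathrm{Td}(X)\,R(X)$$
*in $(\mathbb C/\Lambda_A)\otimes\mathbb Q$. If $A=\mathbb Z$, then $N$ times this identity holds in $\mathbb C/\pi i\mathbb Z$.*

There is no irreducibility, semisimplicity or good reduction hypothesis. The case $A=\mathbb Z$ extends the theorem of [FW] to all dimensions and ranks. The case of a field gives information at a single complex embedding. It applies to every flat bundle on every projective manifold, with $k$ finitely generated and hence $\Lambda_k$ countable.

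The difficult part of Theorem A is the argument of $h_{CM}$. Let $E,F$ be Hermitian holomorphic bundles with Chern connections $\nabla_E,\nabla_F$, and put $I=[0,1]$. A *concordance* $\gamma$ from $E$ to $F$ is a smooth bundle with connection on $I\times X$ whose ends are identified with $(E,\nabla_E)$ and $(F,\nabla_F)$. It is *unitary* if the connection preserves a metric extending the given ones.

For a unitary concordance, the Bismut–Freed connection gives an isometry $\tau_\gamma:\lambda(E)\to\lambda(F)$ for the Quillen metrics. If $E,F$ are defined over $k$, choose $k$-bases and define $\mathrm{ph}(\gamma)\in\mathbb T$ by
$$\tau_\gamma(e/\|e\|)=e^{2\pi i\,\mathrm{ph}(\gamma)}\,e'/\|e'\|.$$
In §5 we define a Chern–Simons number $\mathrm{cs}$ of such an open path.

**Theorem B (open holonomy theorem).** *For every unitary concordance between Hermitian bundles defined over $k$,*
$$N\,\mathrm{ph}(\gamma)=\mathrm{cs}\big(\Psi(\gamma,T_X),1\big)$$
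*in $\mathbb T\otimes\mathbb Q$. If $k\subset\mathbb R$, the identity holds in $\mathbb T$.*

The bundles $E$ and $F$ need not be deformations of each other. Their difference may be a nontrivial class in the Griffiths group. So the theorem does not follow by differentiating in holomorphic families.

The last result needs no projectivity. Given a paired bundle and a metric on $F$, define a smooth isomorphism $\phi:E\to F$ by $\langle\phi e,e'\rangle_F=h(e,e')$. We use $\phi$ to regard $\nabla_F$ as a connection on $E$. Metrics on $E$ and $F$ are *adapted* if $\phi$ is an isometry. Every metric on $E$ belongs to an adapted pair. The notation $\mathrm{ch}[\cdots]$ denotes the transgression form recalled in §2.

**Theorem C.**

1. *Let $X$ be compact Kähler. Choose adapted metrics, and let $\gamma_0$ be the straight path from $\nabla_E$ to $\nabla_F$. Then*
$$h_{CM}(e,e')=\langle\tau_{\gamma_0}e,e'\rangle_{Q}\,\exp\Big(2\pi i\int_X\mathrm{ch}[\nabla_E,\nabla_h,\nabla_F]\,\mathrm{Td}(X)\Big).$$
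2. *Let $\pi:\mathcal Y\to S$ be a proper holomorphic submersion with $\mathcal Y$ Kähler, and let $\mathbf E$ be a paired bundle on $\mathcal Y$. Then $h_{CM}$ is smooth on $S$, and*
$$c_1(\nabla_{h_{CM}})=\big[\pi_*\big(\mathrm{ch}(\nabla_h)\,\mathrm{Td}(T_{\mathcal Y/S})\big)\big]^{(2)} .$$

Like the theorem of Gillet and Soulé, Theorem A is an identity of degrees. We do not claim that the particular isomorphism of [EF] realizes it, and we do not prove an exact immersion formula.

**Method.** We continue the Bismut–Freed connection holomorphically through non-integrable connections, so no moduli space is needed. Related extensions to non-unitary connections appear in [MZ] for eta invariants and in [Hu] for curves. To prove Theorem B, we extend its defect to families on $X\times B$ and show that the defect commutes with direct images in $B$. We then take $B=X$ and use the diagonal.

## 2. Conventions and results used

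Determinant lines and their isomorphisms are taken up to sign. This is harmless because $\pi i\in\Lambda_A$. We write $d^c=(\partial-\bar\partial)/4\pi i$. Varieties over $k$ are identified with their complex points, and their bundles, cycles and morphisms are defined over $k$. In products of characteristic classes we keep only the relevant degree.

For connections $\nabla_0,\dots,\nabla_m$ on one bundle, $\Phi[\nabla_0,\dots,\nabla_m]$ is the integral over the standard simplex of the Chern–Weil form of $\sum t_j\nabla_j$. Thus
$$d\Phi[\nabla_0,\nabla_1]=\Phi(\nabla_1)-\Phi(\nabla_0),$$
$$d\Phi[\nabla_0,\nabla_1,\nabla_2]=\Phi[\nabla_0,\nabla_2]-\Phi[\nabla_0,\nabla_1]-\Phi[\nabla_1,\nabla_2].$$
We also put $\Phi'(\nabla;b)=\frac{d}{d\epsilon}\big|_0\Phi(\frac{i}{2\pi}\nabla^2+\epsilon b)$.

We use the following published results.

**(R1) The determinant line** [BF]. For a family of spin$^c$ Dirac operators twisted by a bundle $\mathcal V$ with unitary connection, the line $\det\ker D^+\otimes(\det\ker D^-)^{-1}$ has a unitary connection. Its first Chern form is $[\int_X\mathrm{ch}(\mathcal V)\mathrm{Td}]^{(2)}$. Its holonomy around a circle is, up to sign, the adiabatic limit of the exponentiated reduced eta invariant of the total space.

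**(R2) Holomorphic families** [BGS, part III]. For a holomorphic Hermitian family on a Kähler fibration, this line with connection is the Knudsen–Mumford determinant with the Chern connection of the Quillen metric. On each fibre the identification is a positive multiple of the Hodge isomorphism.

**(R3) Eta forms.** Let $\mathcal V$ be a bundle with unitary connection on $X\times S$, and suppose $\ker D^-=0$. Give $K=\ker D^+$ its $L^2$ metric and projected connection. The normalized Bismut–Cheeger form $\eta$ satisfies
$$d\eta=\int_X\mathrm{ch}(\mathcal V)\mathrm{Td}(X)-\mathrm{ch}(K).$$
It is additive and commutes with base change. Twisting $\mathcal V$ by a bundle $G$ from $S$ multiplies $\eta$ by $\mathrm{ch}(G)$. The Bismut–Freed connection equals $\nabla^{\det K}-2\pi i\eta^{(1)}$ up to a real form. See [BGV, Chapters 9–10].

For a holomorphic family without higher cohomology, $K$ is the direct image with its Chern connection. In that case $\eta=d^c\xi$, where the torsion form $\xi$ is a real sum of $(p,p)$-forms ([BGS, part II, Theorem 2.9], [BK]).

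For closed $S$ and an odd-dimensional cycle $c$ in $S$, the Cheeger–Simons characters satisfy
$$\mathrm{ch}^{CS}(K)(c)+\int_c\eta\equiv\big(\mathrm{ch}(\mathcal V)\mathrm{Td}(X)\big)^{CS}(X\times c)\pmod{\mathbb Q}.\tag{1}$$
See [Bi, Theorem 1.15], [BS, Theorem 6.19] and [FL, §8].

**(R4) Hermitian arithmetic Riemann–Roch** [GS3, Theorem 7]. Normalize metrics as in [GS3], and put $\widehat{\deg}\,\bar L=-\log\|e\|$ for a basis $e$ of $L$. Then, in $(\mathbb R/\log|A^\times|)\otimes\mathbb Q$,
$$\widehat{\deg}\,\lambda(E)_Q=\widehat{\deg}\big(\widehat{\mathrm{ch}}(E)\widehat{\mathrm{Td}}(\mathcal X)\big)-\tfrac12\int_X\mathrm{ch}(E)\mathrm{Td}(X)R(X).$$
Along a path of metrics $\kappa_t$, the Bott–Chern formula [GS2] reads
$$\frac d{dt}\widehat{\deg}\big(\widehat\Phi(E,\kappa_t)\,y\big)=-\tfrac12\int_X\Phi'(\nabla_{\kappa_t};\kappa_t^{-1}\dot\kappa_t)\wedge\omega_y ,\tag{2}$$
where $\omega_y$ is the curvature form of $y$. We do not require metrics on bundles to be invariant under conjugation. The arithmetic numbers extend to such metrics by (2), and the theorem extends by the anomaly formula of [BGS].

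**(R5) Cycles.** Let $M$ be smooth and projective over $k$, with finitely many locally closed subvarieties $Y_j$. Every Chow class has a representative meeting the $Y_j$ properly. If such a cycle is rationally trivial, it equals $\mathcal Z_1-\mathcal Z_0$ for a cycle $\mathcal Z$ on $\mathbb A^1\times M$ that meets $\{0,1\}\times M$, $\mathbb A^1\times Y_j$ and $\{0,1\}\times Y_j$ properly ([Bl1], [KL, §1]).

Every cycle $Z$ has Green forms of logarithmic type, with any prescribed curvature form in its class. They pull back to Green forms under morphisms in general position. Under any morphism from a smooth variety with no component mapping into $|Z|$, the pull-back is integrable and its $dd^c$ has order zero [GS1, §§1.3, 2.1].

## 3. Proof of Theorem C

### 3.1. The torsion

Let $H$ be a second-order operator with the scalar principal symbol of a Laplacian. Its spectrum is discrete and lies in a parabola. Take $b>0$ different from the real part of every eigenvalue. Let $P$ be the finite-rank spectral projection for real parts less than $b$, and put $Q=1-P$.

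For a differential operator $H'$, the function $\mathrm{Tr}(QH^{-z}H')$ continues meromorphically in $z$. In a holomorphic family it is holomorphic in the parameters. These standard facts follow from the heat expansion with parameters [BGV, Chapter 2]; see also [CM] and [FW, §6].

Write f.p. for the constant term at $z=0$. The regularized determinant and its variation are
$$\det\nolimits_bH=\exp\big(-\partial_z|_0\mathrm{Tr}(QH^{-z})\big),\qquad d\log\det\nolimits_bH=\text{f.p. }\mathrm{Tr}(QH^{-z-1}dH).$$

The pairing $h$ gives an $L^2$ pairing between $C^q=\Omega^{0,q}(X,E)$ and $\Omega^{0,q}(X,F)$. Let $v$ be the transpose of $\bar\partial_F$, and put $\Delta=\bar\partial_Ev+v\bar\partial_E$. This is the Cappell–Miller Laplacian.

The spectral subspaces below $b$ for $\Delta$ and for its transpose are in perfect duality. They compute $H^\bullet(X,E)$ and $H^\bullet(X,F)$, so they give a pairing $h_b$ between $\lambda(E)$ and $\lambda(F)$. The torsion of [CM], written as a pairing, is
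$$h_{CM}=h_b\prod_q(\det\nolimits_b\Delta_q)^{(-1)^qq}.\tag{3}$$

### 3.2. The holomorphic Bismut–Freed connection

Choose adapted metrics and identify $E$ with $F$ smoothly by $\phi$. For $(s,t)\in\mathbb C^2$ put
$$\nabla_{s,t}=\nabla_E+s(\nabla_F-\nabla_h)+t(\nabla_h-\nabla_E),$$
$$u=(1-s)\bar\partial_E+s\bar\partial_F,\qquad v=(1-t)\bar\partial_E^*+t\bar\partial_F^*,\qquad D=u+v.$$
The points $(0,0),(0,1),(1,1)$ correspond to $\nabla_E,\nabla_h,\nabla_F$. On the totally real plane $t=\bar s$, the connection is unitary and $\sqrt2D$ is its Dirac operator.

Let $K_b=K_b^+\oplus K_b^-$ be the spectral subspace of $D^2$ below $b$, graded by the parity of $q$. Put $\mathcal L_b=\det K_b^+\otimes(\det K_b^-)^{-1}$. For $b<c$ write $K_c=K_b\oplus K_{b,c}$. Glue $\mathcal L_b$ to $\mathcal L_c$ by tensoring with
$$\sigma=w\otimes(Dw)^{-1},\qquad 0\ne w\in\det K_{b,c}^+ .$$
This gives a holomorphic line bundle $\mathcal L$ on $\mathbb C^2$.

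Let $\nabla^0$ be the connection induced by $P\circ d$, and put
$$\alpha_b=\text{f.p. }\mathrm{Tr}_{C^+}\big(Q(D^2)^{-z-1}D\,dD\big).$$
We have
$$\nabla^0\sigma=-\mathrm{tr}_{K_{b,c}^+}(D^{-1}dD)\,\sigma=(\alpha_c-\alpha_b)\sigma .$$
So the connections $\nabla^0-\alpha_b$ glue to a holomorphic connection on $\mathcal L$.

On $t=\bar s$ this is the Bismut–Freed connection. Rescaling $D$ changes that connection only by the real exact form that accounts for the change of metric. By (R1), on this plane
$$c_1(\mathcal L)=\Big[\int_X\mathrm{ch}(\nabla_{s,t}+d)\,\mathrm{Td}(X)\Big]^{(2)}.\tag{4}$$
Both sides are holomorphic 2-forms, so (4) holds on all of $\mathbb C^2$.

### 3.3. Two parallel trivializations

Consider the line $s=0$. There $u=\bar\partial_E$ is constant and $u^2=0$, while $v^2$ need not vanish. The operator $\Delta=uv+vu$ preserves degree and commutes with $u$. Moreover $D^2=\Delta+v^2$, where $v^2$ has order zero and degree $-2$.

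Thus $D^2$ is triangular and has the same spectrum as $\Delta$. Its resolvent, spectral projections and complex powers equal those of $\Delta$ plus terms of negative degree.

Filter $K_b$ by $K_b\cap C^{\le q}$. The associated graded space is the spectral subspace of $\Delta$. This is a subcomplex of $(C,u)$ with acyclic complement. We obtain an isomorphism $j_b:\mathcal L_b\to\lambda(E)$.

Define $\beta_q$ by $\beta_0=1$ and $\beta_q\beta_{q+1}=\det_b\Delta_q$. This is the regularized determinant of $\Delta$ on $uC^{q-1}$. The nonzero generalized eigenspaces are acyclic, so $\beta_{n+1}=1$.

**Lemma 3.1.** *The maps $\iota=j_b/\prod_{q\text{ even}}\beta_q$ define a parallel isomorphism from $\mathcal L|_{s=0}$ to the constant line $\lambda(E)$.*

*Proof.* We first check that the maps glue. Split the filtration of $K=K_{b,c}$ compatibly with parity. Then $D=u+D_{-1}+D_{-3}+\cdots$, where the indices are degrees, and $uD_{-1}+D_{-1}u=\Delta$.

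Write $K^q=B^q\oplus W^q$ with $B^q=uK^{q-1}$. Order the summands as
$$K^+=W^0\oplus B^2\oplus W^2\oplus\cdots,\qquad K^-=B^1\oplus W^1\oplus B^3\oplus\cdots .$$
Then $D:K^+\to K^-$ is block triangular. For even $q$ its diagonal blocks are $u:W^q\to B^{q+1}$ and $u^{-1}\Delta:B^q\to W^{q-1}$. Hence
$$j_c(x\otimes\sigma)=j_b(x)\prod_{q\text{ even}}\det(\Delta|B^q)^{-1}.$$
This cancels the change in $\prod_{q\text{ even}}\beta_q$, so the maps glue.

Next, $P\circ d$ preserves the filtration of $K_b$. The induced connection on the graded complex commutes with $u$ and is trivial on cohomology. So $j_b$ is parallel for $\nabla^0$.

Put $\mu_q=\text{f.p. }\mathrm{Tr}_{C^q}(Q\Delta^{-z-1}u\,dv)$. Cyclicity of the trace gives $d\log\det_b\Delta_q=\mu_q+\mu_{q+1}$. Since $\mu_0=0$, it follows that $d\log\beta_q=\mu_q$. Operators of negative degree have trace zero, so
$$\alpha_b=\sum_{q\text{ even}}\mu_q=d\log\prod_{q\text{ even}}\beta_q .$$
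Therefore $\iota$ is parallel for $\nabla^0-\alpha_b$. ∎

On the line $t=1$, the operator $v=\bar\partial_F^*$ is constant and $v^2=0$. Its homology is antidual to $H^\bullet(X,F)$. The same lemma with the grading reversed gives a parallel isomorphism
$$\iota'=j_b'\Big/\prod_{q\text{ even}}\beta_q':\ \mathcal L|_{t=1}\longrightarrow\overline{\lambda(F)}^{\,\vee},$$
where $\beta_q'$ is the regularized determinant of $\Delta$ on $vC^{q+1}$.

### 3.4. Proof of part 1

At $(0,1)$ we have $\beta_q'=\beta_{q+1}$ and $j_b'j_b^{-1}=h_b$. Also
$$\prod_q\beta_q^{(-1)^q}=\prod_q(\beta_q\beta_{q+1})^{(-1)^qq}.$$
Comparing with (3) gives $\iota'\iota^{-1}=h_{CM}$.

Let $\iota_F$ be the analogue of $\iota$ on $s=1$. The same calculation at $(1,1)$ shows that $\iota'\iota_F^{-1}$ is the Quillen metric of $F$.

The Bismut–Freed metric is $|\cdot|^2_{L^2}/\det_b(D^2|_{C^+})$. At $(0,0)$ and $(1,1)$ it equals $|\cdot|^2_{L^2}/\prod_q\beta_q$. So at these points $\iota$ and $\iota_F$ are the isometries of (R2). Through them, transport along the diagonal is $\tau_{\gamma_0}$.

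Since $\iota$ and $\iota'$ are parallel, $h_{CM}$ is transport along $(0,0)\to(0,1)\to(1,1)$ followed by the Quillen metric of $F$. The two transports differ by $\exp(2\pi i\int c_1(\mathcal L))$, where the integral is over the triangle with these three vertices. Formula (4) finishes the proof. ∎

### 3.5. Proof of part 2

Choose adapted metrics on $\mathcal Y$. Part 1 gives $h_{CM}=e^\varphi\langle\tau\,\cdot,\cdot\rangle_Q$, where $\varphi$ is the exponent appearing there. This is smooth by (R2). For $a,b\in\{E,h,F\}$ put
$$\rho_{ab}=-2\pi i\,\big[\pi_*(\mathrm{ch}[\nabla_a,\nabla_b]\,\mathrm{Td})\big]^{(1)}.$$
Then $d\varphi=\rho_{Eh}+\rho_{hF}-\rho_{EF}$.

The connections $\nabla_E$ and $\nabla_h$ have the same (0,1)-part, so $\rho_{Eh}$ has type (1,0). Likewise $\rho_{hF}$ has type (0,1). Hence $\partial\varphi=\rho_{Eh}-\rho_{EF}^{1,0}$.

Applying (R1) over $I\times S$, together with (R2), gives $\tau^*\nabla^{\lambda(F)}=\nabla^{\lambda(E)}+\rho_{EF}$. For local holomorphic frames $e,e'$ we obtain
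$$\partial\log h_{CM}(e,e')=\frac{\nabla^{\lambda(E)}e}{e}+\rho_{EF}^{1,0}+\partial\varphi=\frac{\nabla^{\lambda(E)}e}{e}+\rho_{Eh}.$$
Apply $\frac i{2\pi}d$. The first term gives $\pi_*(\mathrm{ch}(\nabla_E)\mathrm{Td})$ in degree two. The second gives $\pi_*((\mathrm{ch}(\nabla_h)-\mathrm{ch}(\nabla_E))\mathrm{Td})$. ∎

## 4. Differential characters on chains with algebraic boundary

In §§4–6 all varieties are smooth and projective over $k$.

Let $\check{CH}^p(M)$ be the group of pairs $x=(z,\omega_x)$, where $z\in CH^p(M)$ and $\omega_x$ is a closed real $(p,p)$-form in the cohomology class of $z$. Products, pull-backs and smooth direct images are defined componentwise. Hermitian bundles have characteristic classes $\check\Phi(W)$ in this ring.

An *admissible chain* is an integral current $\Gamma$ of dimension $2d+1$ whose boundary is an algebraic $d$-cycle defined over $k$. The next proposition extends to these chains the differential characters of [GS4] and [Ha]. It is related to Bloch's biextension [Bl2].

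**Proposition 4.1.** *There is a biadditive pairing $\langle x,\Gamma\rangle\in\mathbb T$, for $x\in\check{CH}^{d+1}(M)$, such that*
$$\langle x,\Gamma\rangle=\int_\Gamma d^cg$$
*whenever $x=([Z],dd^cg+\delta_Z)$, the cycle $Z$ misses $\Gamma$, and $g$ is smooth near $\Gamma$. It has the following properties.*

- **(P1)** *For a morphism $\nu$, $\langle\nu^*x,\Gamma\rangle=\langle x,\nu_*\Gamma\rangle$. For a projection $p:X\times M\to M$, $\langle p_*x,\Gamma\rangle=\langle x,X\times\Gamma\rangle$.*
- **(P2)** *$\langle x,\partial C\rangle=\int_C\omega_x$, and $\langle(0,dd^c\xi),\Gamma\rangle=\int_\Gamma d^c\xi$ for smooth $\xi$.*
- **(P3)** *On closed chains the pairing lifts to $\mathbb R/\mathbb Z$, and $\check\Phi(W)$ gives the Cheeger–Simons character $\Phi^{CS}(W)$.*
- **(P4)** *For a Hermitian line bundle $L$ and a path $c$ between $k$-points, $2\pi\langle\check c_1(L),c\rangle$ is the argument of parallel transport in $k$-bases.*
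- **(P5)** *If $x\in\check{CH}^1(\mathbb P^1)$ and $\omega_x$ is rotation invariant, then $\langle x,[0,\infty]\rangle=0$.*

*Proof.* *Construction.* Let $Y=\partial\Gamma$. Represent $x$ by a cycle $Z$ missing $|Y|$, and write $\omega=\omega_x$. The real codimension of $|Z|$ is $2d+2$, so $H_{2d+1}(M,M\setminus|Z|)=0$. We can therefore choose $C$ such that $\Gamma'=\Gamma-\partial C$ misses $|Z|$.

For a Green current $g$ of $(Z,\omega)$ that is smooth near $\Gamma'$, put
$$\chi_{Z,\omega}(\Gamma)=\int_{\Gamma'}d^cg+\int_C\omega\ \in\mathbb R/\mathbb Z .$$

Two choices of $g$ differ by a $dd^c$-closed current. By Hodge theory this current is a harmonic form plus $\partial a+\bar\partial a'$. Green operators are pseudolocal, so $a$ and $a'$ can be taken smooth near $\Gamma'$. Harmonic forms are $d^c$-closed. The integral $\int_{\Gamma'}d^c\partial a$ is a multiple of $\int_Y\partial a=0$, and similarly for $a'$. So $\chi$ is independent of $g$.

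Changing $C$ changes $\chi$ by an intersection number with $Z$, which is an integer. Green forms of logarithmic type show that $\chi$ commutes with pull-backs in general position.

*Rational equivalence.* Suppose $Z$ is rationally trivial. We must show that $\chi_{Z,0}(\Gamma)$ vanishes in $\mathbb T$. Write $Z=\mathcal Z_1-\mathcal Z_0$ as in (R5), with respect to $|Y|$, and close up $\mathcal Z$ in $\mathbb P^1\times M$.

By the Künneth formula, the class of $\mathcal Z$ contains a form $\Omega=\omega_1+\mu\wedge\omega_2$. Here $\mu$ is an area form on $\mathbb P^1$, and $\omega_1,\omega_2$ are closed forms of pure type on $M$. Let $G$ be a Green form of logarithmic type for $(\mathcal Z,\Omega)$.

The cycle $\mathcal Z$ meets $\mathbb P^1\times|Y|$ over only finitely many points of $\mathbb P^1$. Choose a path $c$ from $0$ to $1$ avoiding them. We have $\int_{c\times\Gamma}\Omega=0$. Evaluating $\chi_{\mathcal Z,\Omega}$ on $\partial(c\times\Gamma)$ therefore gives
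$$\chi_{Z,0}(\Gamma)=\int_{c\times Y}d^cG=\int_cd^c\psi,\qquad\psi=\int_YG .$$

Since $Y$ bounds, $\int_Y\omega_2=0$. So on $\mathbb A^1$ the current $-dd^c\psi$ is the divisor obtained by projecting $\mathcal Z\cdot(\mathbb A^1\times Y)$. This divisor is defined over $k$. By (R5), $dd^c\psi$ is a measure near $\infty$ as well. Its mass there is an integer, because the total mass is zero.

Hence $\psi=-\log|r|^2+\text{const}$ for some $r\in k(\mathbb P^1)^\times$. It follows that
$$\int_cd^c\psi=\tfrac1{2\pi}\arg\frac{r(0)}{r(1)},$$
which vanishes in $\mathbb T$. If $Y=0$, then $\psi=0$, so the pairing lifts to $\mathbb R/\mathbb Z$.

*Properties.* The first half of (P1) follows by choosing $Z$ in general position. For the second half, choose $Z$ missing $X\times|Y|$, move $\Gamma$ off $p(|Z|)$, and use the Green current $p_*g$. Property (P2) holds by construction.

In (P3), both characters have the same curvature. Their difference is thus a natural class in $H^{\mathrm{odd}}(M,\mathbb R/\mathbb Z)$. Interpolating metrics over $\mathbb P^1\times M$ shows that it is independent of the metrics. Every finite collection of bundles is pulled back from a product of Grassmannians, where odd cohomology vanishes. So the difference is zero.

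For (P4), take a rational section $\ell$ and $g=-\log\|\ell\|^2$. The connection form in the frame $\ell/\|\ell\|$ is $-2\pi i\,d^cg$.

For (P5), represent $x$ by a multiple of the point $-1$. Its Green function is invariant under $z\mapsto\bar z$, so $d^cg$ vanishes along $[0,\infty]$. ∎

## 5. Complex arithmetic characteristic numbers

Everything in this section applies to finite tuples of bundles. We write a single bundle to keep the notation short. Concordances are reparametrized to be constant near their ends when they are composed.

### 5.1. Chern–Simons numbers of concordances

Let $\gamma=(\mathcal V,\nabla)$ be a concordance on $B$ from $E$ to $F$, not necessarily unitary. A *model* of $\gamma$ consists of:

- a Hermitian bundle $W$ on a variety $M$;
- a smooth map $f:I\times B\to M$ whose ends $f_0,f_1$ are $k$-morphisms;
- a smooth isomorphism $f^*W\cong\mathcal V$ that is an algebraic isometry at both ends.

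Models exist by MacPherson's graph construction. Parallel transport along $I$ gives a smooth isomorphism $\phi:E\to F$. Let $M$ be the Grassmann bundle of subspaces of $E\oplus F$ of dimension $\mathrm{rk}\,E$. Let $W$ be the tautological bundle with the induced metric. The graphs of $s\phi$, for $0\le s\le\infty$, define $f$. We call this the *graph model*.

Let $y\in\check{CH}(B)$, and let $Z$ be a cycle on $B$. Write $\Gamma_f$ for the image of $I\times B$ under $(f,\mathrm{pr}_B)$. Define elements of $\mathbb C/\frac1{2\pi}\arg k^\times$ by
$$\mathrm{cs}(\Phi(\gamma),y)=\langle\check\Phi(W)\times y,\Gamma_f\rangle+\int_{I\times B}\Phi[f^*\nabla_W,\nabla]\wedge\omega_y,$$
$$\mathrm{cs}(\Phi(\gamma),Z)=\langle\check\Phi(W),f_*(I\times Z)\rangle+\int_{I\times Z}\Phi[f^*\nabla_W,\nabla].$$

**Lemma 5.1.** *These numbers do not depend on the model.*

*Proof.* By desingularizing $Z$, it suffices to treat the first number. Take two models $(M,W,f)$ and $(M',W',f')$, with the induced isomorphism $a:f^*W\to f'^*W'$. Let $M''$ be the Grassmann bundle of $W\oplus W'$ over $M\times M'$. The graphs of $sa$ define a map
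$$[0,\infty]\times I\times B\longrightarrow M''\times B .$$

Apply (P2) to this chain. By (P1), the faces $s=0$ and $s=\infty$ give the pairings for the two models.

Over the ends of $I$, the map extends to a morphism on $\mathbb P^1\times B$. It pulls the tautological Hermitian bundle back to $\mathcal O(-1)\boxtimes E$ or $\mathcal O(-1)\boxtimes F$. These faces contribute zero by (P1) and (P5). On them the connection is pulled back from $B$.

Consequently the curvature integral over the whole chain is $\int_{I\times B}\Phi[f^*\nabla_W,f'^*\nabla_{W'}]\wedge\omega_y$. This cancels the change in the transgression term. ∎

For a unitary concordance, the graph model shows that these numbers lie in $\mathbb T$. The following properties also follow from the definition.

**(C1)** Under a homotopy of concordances with fixed ends, $\mathrm{cs}$ changes by the integral of $\Phi\wedge\omega_y$ over the homotopy.

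**(C2)** The number $\mathrm{cs}$ is additive under composition. To see this, place both graph models in the Grassmann bundle of $E_0\oplus E_1\oplus E_2$. Two concordances with the same ends have graph models in the same variety. By (P3), the difference of their values on $Z$ is the value on $S^1\times Z$ of the Cheeger–Simons character of the glued bundle.

**(C3)** We have $\mathrm{cs}(\Phi(\nu^*\gamma),Z)=\mathrm{cs}(\Phi(\gamma),\nu_*Z)$. Products of models and (P1) show that the usual identities for direct sums and tensor products hold. They also show that classes of a fixed Hermitian bundle $G$ can be moved into $y$. In particular,
$$\mathrm{cs}(\mathrm{ch}(\gamma\otimes G),y)=\mathrm{cs}(\mathrm{ch}(\gamma),\check{\mathrm{ch}}(G)\,y).$$

**Lemma 5.2.** *If $y=([Z],dd^cg+\delta_Z)$ with $g$ smooth off $|Z|$, then*
$$\mathrm{cs}(\Phi(\gamma),y)=\mathrm{cs}(\Phi(\gamma),Z)+\int_{I\times B}\Phi(\nabla)\wedge d^cg .$$

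*Proof.* Represent $x=\check\Phi(W)$ by a cycle $Z_x$ missing $f_0(|Z|)\cup f_1(|Z|)$, with a Green current $g_x$ smooth off $|Z_x|$. By transversality, we may perturb $f$ with fixed ends so that $f(I\times\bar U)$ misses $|Z_x|$ for some neighbourhood $U$ of $|Z|$.

By Stokes' theorem, both sides change equally when $\nabla$ changes with fixed ends. So we may assume $\nabla=f^*\nabla_W$.

If $Z=0$ and $g$ is smooth, the formula is (P2). Using a cutoff function, we may therefore assume that $g$ has support in $U$. Then $g_x\times\omega_y+\delta_{Z_x}\times g$ is a Green current for $x\times y$ that is smooth near $\Gamma_f$.

Put $\rho=f^*d^cg_x$ on $I\times U$, so that $d\rho=\Phi(\nabla)$. Then
$$\langle x\times y,\Gamma_f\rangle=\int_{I\times B}\rho\wedge\omega_y=\int_{I\times Z}\rho+\int_{I\times B}\rho\wedge dd^cg .$$
Integrate the last term by parts. The boundary terms $\int_Bd^c(f_j^*g_x)\wedge d^cg$ vanish, because the integrands are $d^c$-exact. ∎

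### 5.2. The numbers $\deg^\sharp$

Let $\mathbf E$ be a paired bundle on $\mathcal X$. Choose arbitrary metrics on $E$ and $F$. Let $\gamma_h$ be the concordance given by the broken straight path $\nabla_E\to\nabla_h\to\nabla_F$. A class $y\in\widehat{CH}(\mathcal X)$ has an image in $\check{CH}(X)$, which we also denote by $y$. When $\Phi$ and $y$ have total degree $n+1$, define
$$\deg^\sharp(\Phi(\mathbf E)\cdot y)=\widehat{\deg}\big(\widehat\Phi(E)y\big)+\widehat{\deg}\big(\widehat\Phi(F)y\big)-2\pi i\,\mathrm{cs}(\Phi(\gamma_h),y)\ \in\mathbb C/\Lambda_A.\tag{5}$$

For rational classes we tensor with $\mathbb Q$. If $A=\mathbb Z$, we define $N\deg^\sharp(\mathrm{ch}(\mathbf E)\cdot\widehat{\mathrm{Td}})$ in $\mathbb C/\pi i\mathbb Z$ by using $\mathrm{cs}(\Psi(\gamma_h,T_X),1)$ in the last term. This is the meaning of the last assertion of Theorem A.

**Proposition 5.3.** *The number (5) is independent of the two metrics. Moreover:*

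1. *For Hermitian bundles it equals $2\,\widehat{\deg}(\widehat\Phi(E)y)$.*
2. *For a paired line on $\mathrm{Spec}\,A$, one has $\deg^\sharp c_1(\mathbf E)=-\log h(e,e')$.*
3. *Along a path of pairings, its derivative is $-\int_X\Phi'(\nabla_{h_t};h_t^{-1}\dot h_t)\wedge\omega_y$.*

*Proof.* We use two observations.

(a) Suppose part of a concordance is a path of connections with fixed (0,1)-part. Replacing it by another such path with the same endpoints does not change $\mathrm{cs}$. Indeed, every curvature term of the linear homotopy contains a holomorphic differential of $X$. The integrand in (C1) then contains $n+1$ such differentials and vanishes. The same holds for paths with fixed (1,0)-part.

(b) Adding a term $b_t\,dt$ to a path $\nabla_t$ increases $\mathrm{cs}$ by $\frac i{2\pi}J(b)$, where
$$J(b)=\int_0^1dt\int_X\Phi'(\nabla_t;b_t)\wedge\omega_y .$$

Let $\kappa_t$ be a path of metrics on $E$, and let $\gamma'$ be the path of its Chern connections. Give the pull-back of $E$ to $\mathbb P^1\times X$ the metric $\kappa_{t(z)}$, where $t(z)=|z|^2/(1+|z|^2)$. Its Chern connection restricts on $[0,\infty]\times X$ to $\gamma'+\frac12\kappa^{-1}\dot\kappa\,dt$.

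This concordance has $\mathrm{cs}=0$ by (P1) and (P5). So (b) gives
$$-2\pi i\,\mathrm{cs}(\Phi(\gamma'),y)=-\tfrac12J(\kappa^{-1}\dot\kappa).$$
By (2), this is the change in $\widehat{\deg}(\widehat\Phi(E)y)$ from $\kappa_0$ to $\kappa_1$. By (a), the concordance $\gamma_h$ for $\kappa_0$ may be replaced by $\gamma'$ followed by $\gamma_h$ for $\kappa_1$. Thus (5) is independent of the metric on $E$.

Exchanging $E$ and $F$ replaces $\gamma_h$ by the reverse of its antidual. This sends $\mathrm{cs}$ to $-\overline{\mathrm{cs}}$, and so conjugates (5). Independence of the metric on $F$ follows.

In case 1 we can take $\gamma_h$ constant. In case 2, (P4) and (b) give
$$\exp(2\pi i\,\mathrm{cs})=h(e,e')/(\|e\|\|e'\|).$$

For case 3, consider the path $\nabla_E\to\nabla_{h_0}\rightsquigarrow\nabla_{h_1}\to\nabla_F$, whose middle part is $\nabla_{h_t}$. By (a) it has the same $\mathrm{cs}$ as $\gamma_{h_1}$. Adding $h_t^{-1}\dot h_t\,dt$ turns the middle part into a path on the antidual of $F$ with fixed (1,0)-part. The result has the same $\mathrm{cs}$ as $\gamma_{h_0}$. Now apply (b). ∎

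## 6. Proof of Theorem B

For a variety $M$, let $\mathcal N(M)$ be the kernel of $K_0(M)\to K^0_{\mathrm{top}}(M(\mathbb C))$. After adding trivial bundles, each of its elements has the form $[F]-[E]$ with $E$ and $F$ smoothly isomorphic.

**Lemma 6.1.** *Let $\theta$ be a function from unitary concordances on $M$ to an abelian group. Assume:*

- *(i) $\theta$ depends only on the two Hermitian ends;*
- *(ii) $\theta$ is additive under composition and direct sum;*
- *(iii) $\theta$ vanishes on the restriction to $I\times M$ of any Hermitian bundle on $\mathbb P^1\times M$.*

*Then $\theta$ is induced by a homomorphism on $\mathcal N(M)$.*

*Proof.* By (iii), the value $\theta(E,F)$ is independent of the metrics. An extension deforms to the split extension over $\mathbb P^1$, so $\theta$ vanishes between the two.

Suppose $[E]=[F]$. By the definition of $K_0$, there are exact sequences $0\to G_j'\to G_j\to G_j''\to0$, for $j=1,2$, with
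$$E\oplus G_1'\oplus G_1''\oplus G_2\cong F\oplus G_1\oplus G_2'\oplus G_2''.$$
Hence $\theta(E,F)=\theta(E\oplus G_1\oplus G_2,F\oplus G_1\oplus G_2)=0$. The lemma now follows from (ii). ∎

### 6.1. The defect, and real fields

Put
$$\theta(\gamma)=N\,\mathrm{ph}(\gamma)-\mathrm{cs}(\Psi(\gamma,T_X),1)\in\mathbb T .$$
We check the hypotheses of Lemma 6.1. Condition (ii) is clear.

For (i), glue two concordances to a bundle $\mathcal V$ on $S^1\times X$. The odd complex bordism groups of $BU(r)$ vanish. So $(S^1\times X,\mathcal V)$ bounds a stably complex manifold $W$ with a bundle. By [APS], the reduced eta invariant is $\int_W\mathrm{ch}\,\mathrm{Td}$ modulo $\mathbb Z$, whatever the length of the circle. Since $N$ is even, (R1) gives
$$\mathrm{hol}^N=\exp\big(2\pi i\,\Psi^{CS}(\mathcal V,T_X)(S^1\times X)\big).\tag{6}$$
Together with (C2), this proves (i).

For (iii), let $\mathcal E$ be a Hermitian bundle on $\mathbb P^1\times X$, and let $p$ be the projection to $\mathbb P^1$. By (R2), (P4) and (P1),
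$$\theta=\langle N\check c_1(\lambda(\mathcal E))-p_*\check\Psi(\mathcal E,T_X),\,I\rangle .$$
The class in this pairing has zero curvature form by (R1). A class in $\check{CH}^1(\mathbb P^1)$ is determined by its form, so $\theta=0$.

Thus $\theta$ is a homomorphism $\mathcal N(X)\to\mathbb T$.

Now suppose $k\subset\mathbb R$. Choose metrics invariant under conjugation, and a smooth isometry $E\to F$. Let $\gamma$ be the concordance pulled back from its graph model, with chain $\Gamma=f_*(I\times X)$. Let $\gamma^c$ and $\Gamma^c$ be obtained by conjugating the isometry. In fixed $k$-bases, conjugation negates the phase.

Choose a real cycle $Z$ and a conjugation-symmetric Green current $g$ for $\check\Psi$. Conjugation multiplies $d^cg$ by $(-1)^{n+1}$, and the orientation of $X$ by $(-1)^n$. Hence $\chi_{Z,\omega}(\Gamma^c)=-\chi_{Z,\omega}(\Gamma)$. Applying (6) and (P3) to the loop $\gamma-\gamma^c$ gives
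$$2N\,\mathrm{ph}(\gamma)\equiv2\chi_{Z,\omega}(\Gamma)\pmod{\mathbb Z}.$$
Since $-1\in k^\times$, the subgroup $\frac12\mathbb Z$ vanishes in $\mathbb T$. So $\theta=0$, which proves Theorem B for real $k$.

### 6.2. The defect in families

Let $k$ be arbitrary. Fix an ample line bundle $L$ on $X$ with a positively curved metric. Let $\gamma$ be a unitary concordance on $X\times B$, let $p$ be the projection to $B$, and put $\gamma_m=\gamma\otimes L^m$.

For large $m$, the kernels of $D^-$ vanish over all of $I\times B$. This is the spin$^c$ vanishing theorem [MM], whose estimate is uniform in compact families. The higher cohomology at both ends also vanishes. So the kernel bundle $K_m$ is a unitary concordance on $B$ between the algebraic direct images. Let $\eta_m$ be the eta form.

For a cycle $Z$ on $B$ put
$$\Theta_B(\gamma,Z)=\Big(\mathrm{cs}(\mathrm{ch}(K_m),Z)+\int_{I\times Z}\eta_m-\mathrm{cs}\big(\mathrm{ch}(\gamma_m)\mathrm{Td}(X),X\times Z\big)\Big)_{m\gg0}.$$
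This lies in the $\mathbb Q$-vector space of sequences in $\mathbb T\otimes\mathbb Q$ modulo sequences that are eventually zero. For $y\in\check{CH}(B)$, define $\Theta_B(\gamma,y)$ in the same way, with middle term $\int_{I\times B}\eta_m\wedge\omega_y$.

When $B$ is a point, (R3) and (P4) give
$$N\,\Theta_{\mathrm{pt}}(\gamma,1)=(\theta(\gamma_m))_{m\gg0}.\tag{7}$$

**Lemma 6.2.** *If $y$ has underlying Chow class $[Z]$, then $\Theta_B(\gamma,y)=\Theta_B(\gamma,Z)$. In particular, this value depends only on $[Z]$.*

*Proof.* Let $g$ be a Green current for $(Z,\omega_y)$, smooth off $|Z|$. By Lemma 5.2 and the formula for $d\eta$, the difference is
$$\int_{I\times B}\big(\eta_m\wedge dd^cg-d\eta_m\wedge d^cg\big)=-\int_{\partial I\times B}\eta_m\wedge d^cg .$$
The family is holomorphic at each end, so there $\eta_m=d^c\xi$. The boundary integrands are therefore $d^c$-exact. ∎

**Lemma 6.3.** *Let $\mathcal E$ be a Hermitian bundle on $X\times M$, and let $f:I\times B\to M$ be a smooth homotopy between two morphisms. Then $\Theta_B((1\times f)^*\mathcal E,Z)=0$.*

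*Proof.* Put $\mathcal E_m=\mathcal E\otimes L^m$, with torsion form $\xi_m$. The bundles $\mathcal E_m$ and $p_*\mathcal E_m$ give models of $\gamma_m$ and $K_m$. Also $\eta_m=f^*d^c\xi_m$. By (P1) and (P2), the $m$-th term of $\Theta_B$ is the pairing of $f_*(I\times Z)$ with
$$\check{\mathrm{ch}}(p_*\mathcal E_m)+(0,dd^c\xi_m)-p_*\big(\check{\mathrm{ch}}(\mathcal E_m)\check{\mathrm{Td}}(X)\big)\in\check{CH}(M)_{\mathbb Q}.$$
The Chow component vanishes by Grothendieck–Riemann–Roch. The form component vanishes by (R3). ∎

We now apply Lemma 6.1 to $\Theta_B(\,\cdot\,,Z)$. Condition (i) follows from (C2) and formula (1) on $S^1\times B$. Condition (ii) holds term by term. Condition (iii) is Lemma 6.3 with $M=\mathbb P^1\times B$.

The Chern character identifies $\mathcal N(X\times B)_{\mathbb Q}$ with the group $CH_{\hom}(X\times B)$ of homologically trivial Chow classes with rational coefficients. So $\Theta_B$ is a bilinear function on $CH_{\hom}(X\times B)\times CH(B)_{\mathbb Q}$.

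By (C3), (R3) and Lemma 6.2, twisting $\gamma$ by a bundle $G$ from $B$ has the same effect as multiplying the second argument by $\mathrm{ch}(G)$. Chern characters span $CH(B)_{\mathbb Q}$. Hence
$$\Theta_B(\beta,z)=\vartheta_B(\beta\cdot z),\qquad\text{where }\vartheta_B=\Theta_B(\,\cdot\,,[B]).$$

For a morphism $\nu:B'\to B$, we also write $\nu$ for $1_X\times\nu$. Kernel bundles and eta forms commute with base change, so (C3) gives
$$\vartheta_{B'}(\nu^*\beta\cdot z)=\vartheta_B(\beta\cdot\nu_*z),\qquad z\in CH(B')_{\mathbb Q}.\tag{8}$$

We also have
$$\vartheta_B(w\cdot p^*\alpha)=0\qquad\text{for }w\in CH(X\times B)_{\mathbb Q},\ \alpha\in CH_{\hom}(B).\tag{9}$$
To prove this, let $\delta$ be a unitary concordance on $B$ pulled back from a model $(M,W,f)$. Let $\mathcal E$ be a Hermitian bundle on $X\times B$. Then $\mathcal E\otimes\delta$ is the pull-back of $\mathcal E\boxtimes W$ along the homotopy $(\mathrm{pr}_B,f):I\times B\to B\times M$. Lemma 6.3 applies, and (9) follows by linearity.

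### 6.3. The diagonal argument

**Lemma 6.4.** *Let $q:X\times B\to X$ be the projection. Then $\vartheta_B(\beta)=\vartheta_{\mathrm{pt}}(q_*\beta)$ for all $\beta\in CH_{\hom}(X\times B)$.*

*Proof.* Call $\nu:B'\to B$ *good* if $\vartheta_B\circ\nu_*=\vartheta_{B'}$. It suffices to show that $\mathbb P^l\to\mathrm{pt}$ and closed immersions are good.

By (8) and the projection formula, the required identity holds on every class $\nu^*\beta\cdot z$ with $\beta$ homologically trivial. For $\mathbb P^l\to\mathrm{pt}$, these classes span $CH_{\hom}(X\times\mathbb P^l)$ by the projective bundle formula. If $\nu$ has a retraction, then $\nu^*$ is surjective on $CH_{\hom}$. Both kinds of morphism are therefore good.

For a closed immersion $\nu$ we use deformation to the normal cone [Fu, §5.1]. Let $M$ be the blow-up of $B\times\mathbb P^1$ along $B'\times\{\infty\}$. Its fibre over $0$ is $B$. Its fibre over $\infty$ is the union of the exceptional divisor $\mathbb P$ and the blow-up $\tilde B$ of $B$ along $B'$. Thus $[B]=[\mathbb P]+[\tilde B]$ in $CH^1(M)$.

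Given $\beta\in CH_{\hom}(X\times B')$, let $\tilde\beta$ be the direct image of $\beta\times[\mathbb P^1]$ under the natural embedding $B'\times\mathbb P^1\hookrightarrow M$. It is homologically trivial. Its restrictions over $B$, $\mathbb P$ and $\tilde B$ are $\nu_*\beta$, $s_*\beta$ and $0$, where $s:B'\to\mathbb P$ is the zero section.

The morphism $s$ has a retraction, so it is good. By (8),
$$\vartheta_B(\nu_*\beta)=\vartheta_M(\tilde\beta\cdot[B])=\vartheta_M(\tilde\beta\cdot[\mathbb P])+\vartheta_M(\tilde\beta\cdot[\tilde B])=\vartheta_{\mathbb P}(s_*\beta)=\vartheta_{B'}(\beta).\qquad∎$$

Now let $\alpha\in CH_{\hom}(X)$. Take $B=X$, and let $\Delta_X\subset X\times X$ be the diagonal. Since $q_*([\Delta_X]\cdot p^*\alpha)=\alpha$, Lemma 6.4 and (9) give
$$\vartheta_{\mathrm{pt}}(\alpha)=\vartheta_X([\Delta_X]\cdot p^*\alpha)=0.$$

By (7), every $a\in\mathcal N(X)$ satisfies $\theta(aL^m)=0$ in $\mathbb T\otimes\mathbb Q$ for all large $m$. In $K_0(X)$ we have $(1-L)^{n+1}=0$. This expresses $\theta(aL^m)$ as an integer combination of the next $n+1$ values. Descending induction gives $\theta(a)=0$ in $\mathbb T\otimes\mathbb Q$. Theorem B is proved. ∎

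## 7. Proof of Theorem A

Choose adapted metrics, and put
$$c=\int_X\mathrm{ch}[\nabla_E,\nabla_h,\nabla_F]\,\mathrm{Td}(X).$$
By part 1 of Theorem C,
$$\deg^\sharp\lambda(\mathbf E)=\widehat{\deg}\,\lambda(E)_Q+\widehat{\deg}\,\lambda(F)_Q-2\pi i\,\big(\mathrm{ph}(\gamma_0)+c\big).$$

The triangle $[\nabla_E,\nabla_h,\nabla_F]$ has boundary $\gamma_h-\gamma_0$. Theorem B and (C1) therefore give
$$N\big(\mathrm{ph}(\gamma_0)+c\big)=\mathrm{cs}(\Psi(\gamma_h,T_X),1).$$
This holds modulo torsion in general, and exactly when $k\subset\mathbb R$.

The image of $\widehat{\mathrm{Td}}(\mathcal X)$ in $\check{CH}(X)_{\mathbb Q}$ is $\check{\mathrm{Td}}(X)$. By (C3), the right side is thus $N$ times the Chern–Simons number in the definition (5) of $\deg^\sharp(\mathrm{ch}(\mathbf E)\cdot\widehat{\mathrm{Td}}(\mathcal X))$.

Finally, apply (R4) to $E$ and to $F$. This produces the first two terms of (5). The bundles $E$ and $F$ are smoothly isomorphic, so their $R$-genus terms are equal and add up to $\int_X\mathrm{ch}(E)\mathrm{Td}(X)R(X)$. This proves the identity in $(\mathbb C/\Lambda_A)\otimes\mathbb Q$.

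If $A=\mathbb Z$, then (R4) is an identity of real numbers, and Theorem B holds in $\mathbb R/\frac12\mathbb Z$. Hence $N$ times the identity holds in $\mathbb C/\pi i\mathbb Z$. ∎
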